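# Pixton's formula for curves with planar singularities

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bae, Holmes, Pandharipande, Schmitt and Schwarz proved that Pixton's formula computes the universal double ramification cycle on the Picard stack of nodal curves. We compute this cycle for all projective families of reduced curves with arbitrary planar singularities, with no condition on the components or on the multidegree. The sum over graphs becomes a sum over decompositions of the curve. The edge terms become the free energy of a $\beta$-deformed Chern–Simons matrix model, evaluated on Chern roots at the singular points.

The formula vanishes in codimension greater than the genus, and on nodal curves it restricts to Pixton's formula in every codimension. The proof uses Hecke correspondences and wall-crossing for compactified Jacobians. It does not use Gromov–Witten theory.

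## 0 Introduction

### 0.1 Double ramification cycles

Fix $A=(a_1,\dots,a_n)\in\mathbb Z^n$ with sum $d$. For a family of pointed genus $g$ curves carrying a line bundle $L$ of degree $d$, the double ramification cycle is a codimension $g$ class on the base which represents the condition
$$L\cong\mathcal O_C\Big(\sum_i a_ip_i\Big).\tag{1}$$
Pixton's formula for this class was proven on $\overline{\mathcal M}_{g,n}$ in [JPPZ1] and on spaces of stable maps in [JPPZ2]. The universal statement is [BHPSS, Theorem 7]: on the Picard stack of prestable curves, the class of the closure of (1) is the codimension $g$ part of Pixton's graph sum. The parts of higher codimension vanish [CJ], [BHPSS, Theorem 8].

Later work has produced logarithmic [HMPPS], Hodge [CH] and $K$-theoretic [ACH+] refinements, and versions for semistable degenerations of abelian varieties [BMP, BFIM]. The curves in all these results are nodal. However, linear systems on surfaces, families of spectral curves and alternative compactifications of $\mathcal M_g$ contain cusps, tacnodes and worse singularities. We know of no earlier formula of Pixton's type for such families.

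### 0.2 Planar curves

A *planar curve* is a reduced projective curve of embedding dimension at most 2 at every point. Let $\mathfrak P=\mathfrak P_{g,n,d}$ be the smooth algebraic stack of connected planar curves of arithmetic genus $g$ with

- $n$ distinct nonsingular markings,
- a line bundle $L$ of total degree $d$,
- an ample line bundle $H$.

The bundle $H$ appears in none of our statements. It only ensures that families are projective. The closure of (1) defines, by [BHPSS, Section 2.4], a class
$$\mathsf{DR}_{g,A}\in\mathsf{CH}^g_{\mathsf{op}}(\mathfrak P).$$
On nodal curves, it is the universal double ramification cycle of [BHPSS, Section 3.2].

### 0.3 The formula

#### 0.3.1 Decompositions

Let $\mathfrak P^{(k)}$ parametrize objects of $\mathfrak P$ with an ordered decomposition $C=C_1\cup\dots\cup C_k$. The $C_a$ are flat closed subschemes whose fibers are nonempty subcurves, possibly disconnected, with no common components. We call the index $a$ a *color*. The stack $\mathfrak P^{(k)}$ is smooth, and
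$$j_k:\mathfrak P^{(k)}\to\mathfrak P$$
is finite (Lemma 5). Write $C_a\cdot C_b$ for the length of $C_a\cap C_b$. With $\pi$ the universal curve and $L_A=L(-\sum a_ip_i)$, set
$$d_a=\deg L_A|_{C_a},\qquad \eta=\pi_*\big(c_1(L_A)^2\big).$$

#### 0.3.2 Gaussian averages

Let $R=\mathbb Q[t_1,t_2]^{S_2}$, and let $\mathsf p_0=m,\mathsf p_1,\mathsf p_2,\dots$ be variables. There is a unique $R[m]$-linear map $\langle\,\cdot\,\rangle:R[\mathsf p_0,\mathsf p_1,\dots]\to R[m]$ satisfying $\langle1\rangle=1$ and, for $j\ge0$,
$$\langle \mathsf p_{j+1}O\rangle=\Big\langle\Big(\sum_{i+i'=j-1}\mathsf p_i\mathsf p_{i'}-j(t_1+t_2)\mathsf p_{j-1}\Big)O-t_1t_2\sum_{l\ge1} l\,\mathsf p_{j+l-1}\frac{\partial O}{\partial \mathsf p_l}\Big\rangle .\tag{2}$$
Uniqueness is clear. For existence, take $t_1<0<t_2$ and $\mathsf p_j=t_2\sum_{i=1}^Nx_i^j$. Integration by parts proves (2) for the normalized density
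$$\prod_{i\ne i'}|x_i-x_{i'}|^{-t_2/t_1}\prod_i e^{x_i^2/2t_1}\tag{3}$$
on $\mathbb R^N$, the Gaussian $\beta$-ensemble. The points $(t_1,t_2,m=Nt_2)$ are Zariski dense, so (2) is consistent.

We take one independent copy $\mathsf p^a_j$ for each color, with $m_a=\mathsf p^a_0$. Define linear maps by $\mathsf p^a(x^j)=\mathsf p_j^a$ and $(\mathsf p^a\otimes\mathsf p^b)(x^ix'^j)=\mathsf p^a_i\mathsf p^b_j$. Put $s(x)=2\sinh(x/2)$ and $y_{ab}=y_a-y_b$. Expanding in $x-x'$, define
$$U_k=-\sum_a(\mathsf p^a\otimes\mathsf p^a)\log\frac{s(x-x')}{x-x'}-2\sum_{a<b}(\mathsf p^a\otimes\mathsf p^b)\log\frac{s(y_{ab}+x-x')}{s(y_{ab})},$$
$$\mathcal F_k=t_1t_2\,\log\big\langle\exp(U_k/t_1t_2)\big\rangle .$$

#### 0.3.3 Classes from singular points

By Lemma 10, $\mathcal F_k$ is a power series in $t_1,t_2,m_1,\dots,m_k$. Its homogeneous parts lie in the ideal generated by
$$m_a\sigma_a\quad\text{and}\quad m_am_b\ \ (a\ne b),\qquad\text{where }\sigma_a=(m_a-t_1)(m_a-t_2).$$
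Let $\Sigma_a\subset C_a$ be the relative singular scheme. Define classes on $\mathfrak P^{(k)}$ by
$$\int m_a\sigma_a f=\pi_*\big(f\cap[\Sigma_a]\big),\qquad \int m_am_bf=\pi_*\big(f\cap[C_a\cap C_b]\big).\tag{4}$$
On both loci, $t_1,t_2$ are the Chern roots of the Zariski tangent plane of $C$, and
$$m_a=t_1+t_2+c_1(\omega_{C_a}),\qquad m_{a'}=c_1\big(\mathcal O_{C_a}(C_a\cap C_{a'})\big)\quad(a'\ne a).$$
By Lemma 7, (4) is a well-defined linear map on the ideal.

#### 0.3.4 Calculation of the double ramification cycle

Let $\mathrm{CT}$ denote the constant term of the Laurent expansion in the variables $y_{12},y_{23},\dots,y_{k-1,k}$ in the region $1\gg|y_{12}|\gg\dots\gg|y_{k-1,k}|$. Let $\mathsf P^c_{g,A}$ be the codimension $c$ part of
$$\boxed{\;e^{-\eta/2}\sum_{k\ge1}\frac{(-1)^{k-1}}{k}\;j_{k*}\,\mathrm{CT}\left[\frac{\exp\big(\sum_a d_ay_a+\int\mathcal F_k\big)}{\prod_{a<b}s(y_{ab})^{2\,C_a\cdot C_b}}\right].}\tag{5}$$
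The sum is finite over any base of finite type.

**Theorem 1.** *For all $g\ge0$ and all $A$,*
$$\mathsf{DR}_{g,A}=\mathsf P^g_{g,A}\ \in\ \mathsf{CH}^g_{\mathsf{op}}(\mathfrak P_{g,n,d}).$$

### 0.4 Vanishing

The double ramification relations extend as well.

**Theorem 2.** *For all $c>g$, we have $\mathsf P^c_{g,A}=0$ in $\mathsf{CH}^c_{\mathsf{op}}(\mathfrak P_{g,n,d})$.*

For $c<g$, the class $\mathsf P^c_{g,A}$ is an integral over the compactified Jacobian; see (19).

### 0.5 Nodal curves and first examples

**Theorem 3.** *On the open substack of nodal curves, $\mathsf P^c_{g,A}$ equals Pixton's class $\mathsf P^c_{g,A,d}$ of [BHPSS, Section 0.3.5] for every $c$.*

In [BHPSS, Section 5.5], arbitrary prestable families are reduced to projective ones using invariance properties alone. Theorems 1–3 therefore also give a new proof of [BHPSS, Theorems 7 and 8].

The recursion (2) yields
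$$\mathcal F_1=-m\sigma\Big(\frac1{12}+\frac{5m+6(t_1+t_2)}{1440}+\cdots\Big).$$
As a check, consider two singular curves of genus 1, with $t$ the equivariant parameter of their $\mathbb G_m$-actions.

- For the cuspidal cubic with $L=\mathcal O$, we have $(t_1,t_2,m)=(2t,3t,6t)$. Formula (5) gives $\exp(-t-t^2/2-\cdots)=1-t+0\cdot t^2+\cdots$.
- For two rational curves meeting in a tacnode, take $L=\mathcal O(a\infty_1-a\infty_2)$. Then $(t_1,t_2,m)=(t,2t,4t)$ and $\eta=-2a^2t$, and the reducible locus has class $12t^2$. Formula (5) gives
$$e^{a^2t}\Big(1-t+\tfrac{11}{60}t^2-\big(\tfrac{a^4}2-a^2+\tfrac{11}{60}\big)t^2+\cdots\Big)=1+(a^2-1)t+0\cdot t^2+\cdots .$$

## 1 Notation, conventions, and the plan

### 1.1 Basics

We work over $\mathbb C$ with rational Chow groups. All classes are defined over $\mathbb Q$, and field extension is injective on rational Chow groups. The theorems therefore hold over any field of characteristic zero.

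Both sides of each theorem are pulled back along the smooth map $\mathfrak P_{g,n,d}\to\mathfrak P_{g,0,0}$ given by $L_A$. From now on, $n=d=0$.

Finite type open substacks of $\mathfrak P$, and of the stacks of sheaves below, are quotients of quasi-projective schemes by linearized group actions. Classes on them can be tested on the quasi-projective approximations of [EG1]. By Jouanolou's device, these may be taken affine. We therefore fix a smooth affine variety $B$ with a smooth map $B\to\mathfrak P$, and put
$$B_k=B\times_{\mathfrak P}\mathfrak P^{(k)}.$$
For large $k$, the scheme $B_k$ is empty. Every map $B_{k'}\to B_k$ which merges colors is denoted by $j$. On the curve $\pi:C\to B$, set
$$\xi=c_1(L),\qquad\alpha=c_1(H),\qquad K=c_1(\omega_{C/B}).$$
We write $[z^{-1}]$ for the coefficient of $z^{-1}$ in the expansion at $z=\infty$.

### 1.2 Plan of the paper

Section 2 constructs tautological classes on stacks of sheaves and assigns weights to them. Section 3 defines an explicit Gaussian functional on these classes and proves a recursion for it. Section 4 shows that integrals of the smallest possible weight over compactified Jacobians satisfy the same recursion. Section 5 writes $\mathsf{DR}$ as such an integral and deduces Theorems 1 and 2. Theorem 3 is proven in Section 6, and the sources of the method are discussed in Section 7.

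## 2 Sheaves and Hecke correspondences

### 2.1 Overview

For curves on a smooth projective surface, the formulas of this section are standard; see [Ne]. Our family need not lie on a family of smooth surfaces. We use a surface near the singular points only, and keep track of supports.

### 2.2 Moduli of sheaves

Let $\Sigma\subset C$ be the reduced relative singular locus. It is finite over $B$, hence affine. An *étale neighborhood* of $\Sigma$ means an étale map which is an isomorphism over $\Sigma$.

**Lemma 4.** *Some affine étale neighborhood $C^\circ\to C$ of $\Sigma$ is a relative Cartier divisor in a smooth affine family of surfaces $S\to B$.*

*Proof.* Embed $C$ in $P=\mathbb P^N_B$. Choose an affine scheme $\tilde P\to P$ which is a torsor under a vector bundle. The torsor has a section over $\Sigma$, cut out in $\tilde P|_\Sigma$ by a section of that vector bundle. Extend the latter section to $\tilde P$. Its zero scheme, after shrinking, is an affine étale neighborhood $P'$ of $\Sigma$ in $P$.

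Let $\mathcal I$ be the ideal of $C$. Since $\Omega_{C/B}|_\Sigma$ is locally free of rank 2, the image $E$ of $\mathcal I|_\Sigma\to\Omega_{P/B}|_\Sigma$ is a subbundle of rank $N-2$. Vector bundles lift along henselian pairs, so we may assume $E$ extends to $P'$. Lift a splitting $E\to\mathcal I|_\Sigma$ to a map $E\to\mathcal I\mathcal O_{P'}$. Near $\Sigma$, its image defines $S$. ∎

Let $\mathcal M\to B_k$ be the stack of tuples $(F_1,\dots,F_k)$, where $F_a$ is torsion-free of rank 1 on $C_a$. Let $\mathcal H_a$ parametrize such tuples together with a point $x\in C_a$, a line $\mathcal L$, and an exact sequence
$$0\to F_a'\to F_a\to\mathcal L\otimes\mathcal O_x\to0 .$$
The maps $q,q':\mathcal H_a\to\mathcal M$ retain $F_a$ and $F'_a$ respectively. Put $h=c_1(\mathcal L)$.

On $S\times_B\mathcal M$, the sheaf $F_a$ has a resolution $E_1\to E_0$ by vector bundles of equal rank. Its determinant is an equation for $C_a$. Let $E_1'\to E_0'$ resolve $F'_a$. For $x\in C^\circ$, the stack $\mathcal H_a$ has two descriptions over $S\times_B\mathcal M$:

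- via $q$, it is the zero locus of $E_1\to\mathcal L$ in the bundle of quotient lines $E_0\to\mathcal L$;
- via $q'$, it is the zero locus of $\mathcal L\to E_0'\otimes\det T_S$ in the bundle of lines $\mathcal L\subset E_1'\otimes\det T_S$.

Here $T_S$ is the relative tangent bundle.

**Lemma 5.** *The map $B_k\to B$ is finite. The stacks $B_k$, $\mathcal M$ and $\mathcal H_a$ are smooth, and both zero loci above are cut out transversally. At a general point of $B_k$, every $C_a$ is nonsingular.*

*Proof.* Over a discrete valuation ring, the closure of a subcurve of the generic fiber is locally a divisor in a regular threefold. Its special fiber thus has no embedded points and is a subcurve. Hence $B_k\to B$ is proper, and its fibers are finite.

On a reduced curve, there is no obstruction to globalizing deformations given at finitely many points. Locally, deformations of the $C_a$ are obtained by deforming their equations independently. Deformations of the pairs $(C_a,F_a)$ are obtained by deforming square matrices $M_a$, as in [FGS]. Both problems are unobstructed, and a general deformation of an equation is nonsingular. The zero loci have equations $\lambda M_a(x)=0$ and $M'_a(x)\lambda=0$ with $\lambda\neq0$. Varying the constant term of the matrix proves transversality. ∎

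Thus $q$ and $q'$ are projective and lci. Over $C^\circ$, their virtual tangent bundles are
$$T_q=T_S+F_a^\vee\otimes\mathcal L-\mathcal O,\qquad T_{q'}=T_S-F'_a\otimes\mathcal L^{-1}\otimes\det T_S-\mathcal O,\tag{6}$$
where duals and restrictions to $x$ are derived and taken on $S$. The Koszul resolutions of the zero loci compute the derived pushforwards to $C_a\times_{B_k}\mathcal M$:
$$R(x,q)_*\mathcal L=F_a,\qquad R(x,q')_*\mathcal L^{-1}=\mathcal Hom(F'_a,\omega_{C_a}).\tag{7}$$

### 2.3 Symbols and weights

Let $\mathsf R=R[\xi,\alpha][\mathsf p^a_j]$. We identify the $\mathsf p^a_j$ with characteristic classes of $F_a$ on $S$ by
$$Y_a(z):=1+\sum_{j\ge0}\mathsf p^a_jz^{-j-1}=\frac{\prod_i(z-e_{1,i})}{\prod_i(z-e_{0,i})},$$
where $e_{1,i}$ and $e_{0,i}$ are the Chern roots of $E_1$ and $E_0$. With $t_1,t_2$ the Chern roots of $T_S$, every characteristic class of $T_S,L,H,F_a,\mathcal L$ has a *symbol* in $\mathsf R[h]$. For example, $K=\sum m_a-t_1-t_2$. Let $\mathsf p^a:\mathsf R[h]\to\mathsf R$ be the $\mathsf R$-linear map $h^j\mapsto\mathsf p^a_j$.

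Give $\mathsf p^a_j$ *weight* $j$, give $h$ weight 1, and give $t_1,t_2,\xi,\alpha$ weight 0. Since $\mathsf p^a_j$ has codimension $j+1$, Newton's identities give
$$\mathrm{ch}_{j+1}(F_a)=\mathsf p_j^a/j!+\text{lower weight}.\tag{8}$$

Let $\epsilon_a$ be the substitution $\mathsf p^a_j\mapsto t_2h^j$ and $\mathsf p^b_j\mapsto0$ for $b\ne a$. It describes a nonsingular point of $C$ lying on $C_a$, with tangent class $t_1$ and normal class $t_2$. We define weight-graded subspaces:

- $\mathsf V_a\subset\mathsf R[h]$ consists of the $v$ for which $\epsilon_av$ does not involve $t_2$, and $\mathsf V_a^\circ=\ker\epsilon_a$.
- $\mathsf E\subset\mathsf R$ consists of the $O$ in the ideal generated by all $\mathsf p^a_j$ for which no $\epsilon_aO/t_2$ involves $t_2$. The ideal $\mathsf E^\circ\subset \mathsf E$ is the common kernel of the $\epsilon_a$.

Let $\tau^a_j$ be the codimension $j+1$ part of $\mathrm{ch}(F_a)\mathrm{td}(T_S)$. Since $\epsilon_a\sum_j\tau^a_j=t_2e^ht_1/(1-e^{-t_1})$, we have
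$$\mathsf V_a=\mathsf V_a^\circ\oplus\mathbb Q[\xi,\alpha,K,h],\qquad \mathsf E=\mathsf E^\circ\oplus\bigoplus_{a,j}\mathbb Q[\xi,\alpha,K]\,\tau_j^a .\tag{9}$$

**Lemma 6.** *We have $\mathsf E=\sum_a\mathsf p^a(\mathsf V_a)$, and the positive weight part of $\mathsf E$ is $\sum_a\mathsf p^a(h\mathsf V_a)$. The same holds for $\mathsf E^\circ$ and $\mathsf V_a^\circ$.*

*Proof.* The ideal $\mathsf E^\circ$ is generated by
$$\mathsf p^a_i\mathsf p^b_j\ \ (a\ne b),\qquad \mathsf p^a_i\mathsf p^a_j-m_a\mathsf p^a_{i+j}\ \ (i,j\ge1),\qquad\sigma_a\mathsf p^a_j .$$
Indeed, modulo the first two types, an element of $\mathsf E^\circ$ is $\sum\mathsf p^a(v_a)$ with $v_a\in R[\xi,\alpha,m_a,h]$. Vanishing at $m_a=t_2$ then forces $\sigma_a\mid v_a$.

A generator of the second type equals $\mathsf p^a\big(h^i(\mathsf p^a_j-m_ah^j)\big)$. In a monomial multiple of any other generator, replace one factor $\mathsf p^{a'}_j$ outside $\sigma_a$ by $h^j$, choosing $j>0$ if possible. The result lies in $\mathsf V^\circ_{a'}$. This proves the claims for $\mathsf E^\circ$. Finally, $\mathsf E/\mathsf E^\circ$ is spanned by the $\mathbb Q[\xi,\alpha,K]\mathsf p^a_j$. ∎

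### 2.4 Classes with support

A *local datum* over an affine scheme $T$ consists of a smooth affine family of surfaces $S\to T$, a section $x$, and maps $M_a:E^a_1\to E^a_0$ of bundles of equal rank on $S$. We view $M_a$ as a complex $F_a$. Auxiliary vector bundles may also be included. A *Hecke datum* of color $a$ has, in addition, a line bundle quotient $\mathcal L$ of $\operatorname{coker}x^*M_a$.

Let $T_{\rm sing}\subset T$ be the locus where $\prod_a\det M_a$ vanishes to order at least 2 at $x$ on the fiber. A *natural class* assigns to each datum a bivariant class [Fu, Chapter 17] for $T_{\rm sing}\to T$. It must commute with base change and be unchanged when $S$ is replaced by an étale neighborhood of $x$. By the approximations of Section 1.1, natural classes are also defined over our stacks.

**Lemma 7.**

1. *After forgetting supports, a natural class is a universal polynomial in the Chern classes of the datum along $x$. This polynomial, its symbol, determines the natural class.*
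2. *Every element of $\mathsf E^\circ$ (for local data) or $\mathsf V_a^\circ$ (for Hecke data) is the symbol of a natural class, with $\xi,\alpha$ acting by cap product. This class depends on the $F_a$ only up to quasi-isomorphism.*

*Proof.* (1) After shrinking $S$, choose an étale map from $S$ to the total space of $x^*T_S$ sending $x$ to the zero section. Identify each bundle with the pullback of its restriction to $x$. The linear homotopy from $M_a$ to its first-order Taylor polynomial preserves $T_{\rm sing}$ and $\mathcal L$.

By homotopy invariance, a natural class is therefore pulled back from the universal datum with affine-linear $M_a$. Its base is $[\mathbb V/G]$, where $\mathbb V$ is a representation and $G$ is a product of general linear groups, or a parabolic subgroup of one. We must show that
$$\mathsf{CH}^G_*(\mathbb V_{\rm sing})\to\mathsf{CH}^G_*(\mathbb V)$$
is injective.

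The complement $W=\mathbb V\setminus\mathbb V_{\rm sing}$ has at most $k+1$ strata. On one stratum, all $M_a(0)$ are invertible. On each of the others, exactly one $M_a(0)$ is singular, it has corank 1, and $d\det M_a(0)\ne0$. Every stratum is an affine bundle over some $G/G'$, where $G'$ is an extension of a product of general linear groups by a unipotent group.

The first higher Chow group of $BG'$ is $\mathsf{CH}^*(BG')\otimes\mathbb C^\times$. By the localization sequence, $\mathsf{CH}^G(W,1)$ is then generated by $\mathsf{CH}^G(W)\otimes\mathbb C^\times$. These generators extend to $\mathbb V$. Hence the boundary map to $\mathsf{CH}_*^G(\mathbb V_{\rm sing})$ vanishes, which proves injectivity.

(2) For Hecke data, $W$ is a single stratum, and restriction to $W$ is $\epsilon_a$. By excision, every $v\in\mathsf V_a^\circ$ lifts to $\mathbb V_{\rm sing}$.

For a local datum, apply the lift of $v$ on the zero locus of $E^a_1\to\mathcal L$ in the bundle of quotient lines of $E^a_0$. Push forward using the localized top Chern class. The result is a natural class with symbol $[h^{-1}](vY_a(h))=\mathsf p^a(v)$. By Lemma 6, these symbols span $\mathsf E^\circ$.

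Two quasi-isomorphic complexes on $S$ become isomorphic after adding summands $\mathrm{id}:E\to E$. By (1), adding such a summand does not change the lift. ∎

Apply the lemma to $T=S\times_B\mathcal M$, where $T_{\rm sing}=\Sigma\times_B\mathcal M$ is finite over $\mathcal M$. Pushing forward, each $O\in\mathsf E^\circ$ gives a class $\int O$ on $\mathcal M$. In weight zero, uniqueness shows that this is (4).

On the second summand of $\mathsf E$ in (9), define $\int$ using the Baum–Fulton–MacPherson class of $F_a$ [Fu, Chapter 18]. It is characterized by
$$\int e^{c_1(N)}\sum_j\tau^a_j=\mathrm{ch}\,R\pi_*(F_a\otimes N)\tag{10}$$
for all products $N$ of powers of $L,H,\omega_{C/B}$.

Similarly, Lemma 7 and (9) define a map $\mathsf V_a\to\mathsf{CH}^*(\mathcal H_a)$. It is a ring homomorphism, because the lifts are $\mathsf R[h]$-linear by uniqueness.

### 2.5 Calculation with symbols

A superscript $\pm$ will denote the substitution
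$$Y_a(z)\mapsto Y_a(z)\Big(1+\frac{t_1t_2}{(z-h)(z-h+t_1+t_2)}\Big)^{\pm1},$$
which adds or removes $\mathcal L\otimes\mathcal O_x$.

**Proposition 8.** *The following rules hold for $O\in\mathsf E$ and $v\in\mathsf V_a$.*

1. *Twisting $F_a$ by a line bundle of class $y$ from the base acts by the translation $\mathsf p^a_j\mapsto\mathsf p^a((h+y)^j)$, and on $\mathcal H_a$ also by $h\mapsto h+y$.*
2. *Restriction to direct sums $F_a=F_{a'}\oplus F_{a''}$ acts by $Y_a\mapsto Y_{a'}Y_{a''}$.*
3. *$q^*\!\int O-q'^*\!\int O=DO$, where $DO=(O-O^-)/t_1t_2$.*
4. *$q_*v=\int\mathsf p^a(v)$ and $q'_*v=-\int[h^{-1}]\big(v^+/Y_a(h-t_1-t_2)\big)$.*

*Moreover, $\mathrm{ch}(T_q)$ and $\mathrm{ch}(T_{q'})$ are the classes with the symbols given by (6).*

*Proof.* The operations respect the spaces $\mathsf E,\mathsf V_a$ and the ideals $\mathsf E^\circ,\mathsf V^\circ_a$. For $D$ and $q'_*$, this follows because $\epsilon_a(Y_a^-)$ is $\epsilon_a(Y_a)$ with $h$ replaced by $h-t_1$. The other cases are immediate.

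*Tangent bundles.* Consider the maps of cotangent complexes $\mathbb L_{C_a}\to\mathbb L_q$ and $\mathbb L_{C_a}\to\omega_{C_a}$, and the inclusion $\omega_{C_a}\to\omega_C|_{C_a}$. They are quasi-isomorphisms away from $\Sigma$.

The first cone is pulled back from the space of matrices, since $C_a\times_{B_k}\mathcal M$ and $\mathcal H_a$ are cut out by regular sections. The other two are Koszul complexes of $d\det M_a$ and of $\prod_{b\ne a}\det M_b$. Hence $\mathrm{ch}(T_q)-e^{-K}$ is a natural class, and Lemma 7 identifies it. The same argument applies to $q'$.

*Symbols in $\mathsf E^\circ$ and $\mathsf V_a^\circ$.* In rules 1, 2 and 4, both sides come from natural classes. Their symbols agree; for rule 4, use the projective bundle formula and the two descriptions of $\mathcal H_a$. Lemma 7 gives equality.

For rule 3, we show that the difference of the lifts of $O$ for $F_a$ and $F_a'$ is the pushforward along $x$ of a natural class of Hecke data. Restricting back to $x$ multiplies by $t_1t_2$, so that class must have symbol $DO$. The Chern characters of $F_a$ and $F'_a$ differ by a class localized on $x$. By the product rule, it therefore suffices to treat generators of $\mathsf E^\circ$.

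For $\mathrm{ch}_i(F_b)\mathrm{ch}_j(F_{b'})$ with $b\ne b'$, and for $\sigma_b\,\mathrm{ch}_j(F_b)$, use additivity of localized Chern characters.

As the remaining generators, we may take the components of $\mathrm{ch}(\mathbb S_\lambda F_b)$ for Schur complexes with $\lambda\supset(2,2)$. To see this, recall that the Schur functions $s_\lambda$ with $\lambda\supset(2,2)$ span the kernel of evaluation on a difference of two one-letter alphabets. On alphabets of rank zero, this kernel is preserved by the shift $u\mapsto u-1$. Each homogeneous element of the kernel is therefore the lowest term of a linear combination of the $\mathrm{ch}(\mathbb S_\lambda F_b)$.

These Schur complexes are acyclic where $M_b$ has corank at most 1. So the cone of $\mathbb S_\lambda F'_a\to\mathbb S_\lambda F_a$ is supported on $x(T_{\rm sing})$, and its localized Chern character is the required natural class.

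*The remaining symbols.* Rules 1–3 follow directly from (10). By (7) and Grothendieck–Riemann–Roch,
$$q_*\big(e^{c_1(N)+h}\,\mathrm{td}\,T_q\big)=\mathrm{ch}\,R\pi_*(F_a\otimes N).$$
Using Serre duality as well,
$$q'_*\big(e^{c_1(N)-h}\,\mathrm{td}\,T_{q'}\big)=-\mathrm{ch}\,\big(R\pi_*(F'_a\otimes N^{-1})\big)^\vee.$$
The same calculation over the space of matrices proves the corresponding identities of symbols. In each case, the components of the integrands span $\mathsf V_a/\mathsf V_a^\circ$. This proves rule 4. ∎

Let $\mathsf E_0$ be the weight zero part of $\mathsf E$. Define weight-graded algebras
$$\mathsf A=\mathsf{CH}^*(B_k)\otimes_{\operatorname{Sym}\mathsf E_0}\operatorname{Sym}\mathsf E,\qquad\mathsf A_a=\mathsf A\otimes\mathsf V_a,$$
and denote the generators of $\mathsf A$ by $\int O$. Their elements define classes on $\mathcal M$ and, via $q^*$, on $\mathcal H_a$. Proposition 8 defines translations and maps $q_*,q'_*:\mathsf A_a\to\mathsf A$ at this formal level.

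An element is *invariant* if it is fixed by the translations of all colors. Homogeneous components of invariant elements are invariant, and $q_*,q_*'$ preserve invariance.

Fix $a$ and drop it from the notation. The leading part of $D$ is
$$\nabla=\sum_j jh^{j-1}\,\partial/\partial\mathsf p_j .$$
Extend $\nabla$ to a derivation $\mathsf A\to\mathsf A_a$ by $\int O\mapsto\nabla O$. For $v\in\mathsf V_a$ and $\Phi\in\mathsf A$, set
$$\operatorname{div}v=(t_1+t_2)\,\mathsf p(\partial_hv)-(\mathsf p\otimes\mathsf p)\frac{v(x)-v(x')}{x-x'}+t_1t_2\,\mathsf p(\nabla v),$$
$$\operatorname{Div}(\Phi v)=\Phi\int\operatorname{div}v+q_*(v\nabla\Phi).$$
Expanding rules 3 and 4 gives, for $w\in\mathsf A_a$ of weight $n$,
$$q'_*w=q_*w+\operatorname{Div}w+(\text{weight}\le n-2).\tag{11}$$
As leading parts, $\nabla$ and $\operatorname{div}$ also respect the spaces $\mathsf E,\mathsf V_a$ and their ideals.

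### 2.6 The Todd class

**Lemma 9.** *Let $k=1$. Each $\mathrm{td}_n(T_{\mathcal M/B})$ is represented by an invariant element of $\mathsf A$ of weight at most $n$. The weight $n$ terms, summed over $n$, give $\exp\int U_1$.*

*Proof.* We claim
$$\mathrm{ch}\,T_{\mathcal M/B}=-\mathrm{ch}\,R\pi_*\mathcal O_C+\int\Big((1-e^m)(1-e^{-m})-\mathrm{ch}(F^\vee)\,\mathrm{ch}(F)\Big)\mathrm{td}(T_S).$$
The integrand lies in $\mathsf E^\circ$, and the equality holds where $F$ is a line bundle. Applying $q^*-q'^*$ to either side gives $\mathrm{ch}(T_{q'}-T_q)$, by (6) and rule 3. The difference $\beta$ of the two sides therefore satisfies $q^*\beta=q'^*\beta$.

Over a finite type open substack of $\mathcal M$, consider the bundle of maps $H^{-N}\to F$. The noninjective maps have codimension tending to infinity with $N$, so we may test $\beta$ on the injective ones. Complete flags $H^{-N}\subset\dots\subset F$ form a proper surjective cover of this locus. On that cover, $\beta(F)=\beta(H^{-N})=0$. Hence $\beta=0$.

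By (8), the weight $n$ part of $n!\,\mathrm{ch}_n(T_{\mathcal M/B})$ is $\int(\mathsf p\otimes\mathsf p)(x-x')^n$ for $n>0$. The lemma follows from $\log\frac{u}{1-e^{-u}}=\frac u2-\log\frac{s(u)}u$. ∎

## 3 The Gaussian functional

### 3.1 Averages of tautological classes

Define multilinear maps $\kappa$ by the cumulant expansion
$$t_1t_2\log\langle e^{U/t_1t_2}\rangle=\sum_{n\ge1}\frac1{n!}\kappa(\underbrace{U,\dots,U}_n).$$

**Lemma 10.** *The maps $\kappa$ send tuples in $\mathsf E$ to $\mathsf E_0$, and tuples in $\mathsf E^\circ$ to $\mathsf E^\circ\cap \mathsf E_0$. The rule*
$$\Big\langle\exp\int U\Big\rangle=\exp\int t_1t_2\log\langle e^{U/t_1t_2}\rangle$$
*defines a $\mathsf{CH}^*(B_k)$-linear map $\mathsf A\to\mathsf{CH}^*(B_k)$, and*
$$\langle q_*(hw)+\operatorname{Div}w\rangle=0\qquad\text{for all }w\in\mathsf A_a.\tag{12}$$

*Proof.* Equation (2) says $\langle\mathsf p(hv)+\operatorname{div}v\rangle=0$ for all $v\in\mathsf R[h]$. Replacing $v$ by $ve^{U/t_1t_2}$ gives
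$$\big\langle\big(\mathsf p(hv)+\operatorname{div}v+\mathsf p(v\nabla U)\big)e^{U/t_1t_2}\big\rangle=0.\tag{13}$$
Divide by $\langle e^{U/t_1t_2}\rangle$ and polarize in $U$. This expresses $\kappa(\mathsf p(hv),O_2,\dots,O_n)$ through cumulants of smaller total weight. The first assertion follows by induction from Lemma 6.

Next,
$$\Big\langle\int O\cdot e^{\int U}\Big\rangle=\big\langle e^{\int U}\big\rangle\int\frac{\langle Oe^{U/t_1t_2}\rangle}{\langle e^{U/t_1t_2}\rangle}.$$
So (13) gives (12) for $w=ve^{\int U}$, and polarization gives it for all $w$. ∎

The coefficients of $U_k$ lie in $\mathsf E^\circ$. This proves the assertion about $\mathcal F_k$ in Section 0.3.3.

### 3.2 Iterated residues

Let $I$ be a set of size $l$, and let $f$ lie in the ring generated by the $y_{ij}^{\pm1}$ for distinct $i,j\in I$. For a bracketing $T$ of letters $e_i$, $i\in I$, define $\operatorname{Res}_T$ to be the identity if $l=1$, and otherwise
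$$\operatorname{Res}_{[T_1,T_2]}f=\operatorname{Res}_{T_1}\operatorname{Res}_{T_2}\,[z^{-1}]f(y_{I_1}+z,y_{I_2}).$$
Here $I_1,I_2$ are the letters of $T_1,T_2$. The coefficient of $z^{-1}$ is translation invariant in each group separately.

This operation is antisymmetric. It satisfies the Jacobi identity by the residue theorem: a large circle around two clusters is the sum of circles around each. So $\operatorname{Res}_T$ extends linearly to multilinear Lie elements $T$.

Consider the sum over orderings of $I$,
$$\Omega_I=\sum\frac{e_{i_1}\cdots e_{i_l}}{y_{i_1i_2}\cdots y_{i_{l-1}i_l}} .$$
Comparing coefficients of words gives, for $i\ne j$,
$$\Omega_I=\sum_{b\ne i}\frac1{y_{ib}}\,\Omega_{I\setminus i}\big|_{e_b\mapsto[e_i,e_b]},\qquad y_{ij}\,\Omega_I=\sum_{\substack{I=I_1\sqcup I_2\\ i\in I_1,\ j\in I_2}}[\Omega_{I_1},\Omega_{I_2}].\tag{14}$$
The first identity is a partial fraction expansion. For the second, write $y_{ij}$ as a telescoping sum of consecutive differences. In particular, $\Omega_I=\sum_T\omega_TT$ is a Lie element with rational coefficients $\omega_T$. Define
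$$\Lambda_I(f)=(-1)^{l-1}\sum_T\operatorname{Res}_T(\omega_Tf).$$

**Lemma 11.**

1. *$\Lambda_I$ is $(-1)^{l-1}/l$ times the sum of $\mathrm{CT}$ over all orderings of $I$. It kills homogeneous functions of nonzero degree, and $\Lambda_I(1)=(-1)^{l-1}(l-1)!$.*
2. *$\Lambda_I(f)=-\Lambda_{I\setminus i}\big(\sum_{b\ne i}\operatorname{Res}_{y_i=y_b}f/y_{ib}\big)$ for $l>1$.*
3. *$\Lambda_I(y_{ij}f)=-\sum_{i\in I_1,\,j\in I_2}\Lambda_{I_1}\Lambda_{I_2}[z^{-1}]f(y_{I_1}+z,y_{I_2})$.*

*Proof.* By the Dynkin–Specht–Wever lemma, replacing each word by its bracketing $[e_{i_1},[e_{i_2},\dots]]$ multiplies $\Omega_I$ by $l$. This gives (1). Parts (2) and (3) are the two identities (14). ∎

### 3.3 The loop equation

Split each color $a$ into $l_a\ge1$ colors, indexed by a set $I_a$. For $\Phi\in\mathsf A$, define $\Phi(y)$ over $B_{\sum l_a}$ by
$$\mathsf p^a_j\mapsto\sum_{i\in I_a}\mathsf p^i\big((h+y_i)^j\big).$$
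When the $y_i$ are given weight 1, this is the leading part of rules 1 and 2 of Proposition 8. Set
$$\mathcal N=\prod_a\ \prod_{i<i'\in I_a}y_{ii'}^{-2C_i\cdot C_{i'}}\exp\Big(-2\int(\mathsf p^i\otimes\mathsf p^{i'})\log\Big(1+\frac{x-x'}{y_{ii'}}\Big)\Big).$$
For invariant $\Phi$, define
$$\mathbf G(\Phi)=\sum_{l_1,\dots,l_k\ge1}\frac1{l_1!\cdots l_k!}\;j_*\,\Lambda_{I_1}\cdots\Lambda_{I_k}\langle\Phi(y)\,\mathcal N\rangle\ \in\mathsf{CH}^*(B_k).$$

For $w\in\mathsf A_a$ and $i\in I_a$, let $w_i(y)\in\mathsf A_i[y]$ be obtained by the same substitution together with $h\mapsto h+y_i$. Put $\nu_a=\deg H|_{C_a}$. Splitting only the color $a$, into two colors called 1 and 2, define
$$\operatorname{Wall}(w)=\frac{\nu_2}{\nu_a}\,[z^{-1}]\big(\mathcal N\,q_*w_1(y)\big)\big|_{y_1=z,\ y_2=0}.$$
If $w$ is invariant of weight $n$, then $\operatorname{Wall}(w)$ is invariant of weight $n+1-2C_1\cdot C_2$.

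**Proposition 12.** *If $w\in\mathsf A_a$ is invariant and $q_*w=0$, then*
$$\mathbf G\big(q_*(hw)+\operatorname{Div}w\big)=-j_*\mathbf G(\operatorname{Wall}w).$$

*Proof.* Fix a splitting. The logarithmic derivatives of $\mathcal N$ supply exactly the cross terms of $-(\mathsf p^a\otimes\mathsf p^a)\frac{v(x)-v(x')}{x-x'}$. Therefore
$$\sum_{i\in I_a}\operatorname{Div}(w_i\mathcal N)=(\operatorname{Div}w)(y)\,\mathcal N.$$
Put $f_i=\langle\mathcal N q_*w_i\rangle$. Since $q_*w=0$, we have $\sum_i f_i=0$. Applying (12) to each $w_i\mathcal N$ gives
$$\big\langle(q_*(hw)+\operatorname{Div}w)(y)\,\mathcal N\big\rangle=\sum_{i\in I_a}y_if_i=\sum_{i,i'\in I_a}\frac{\nu_{i'}}{\nu_a}\,y_{ii'}f_i .$$
Now apply Lemma 11(3). For a partition $I_a=I'\sqcup I''$, summing over $i\in I'$ and $i'\in I''$ gives the splitting of $-\operatorname{Wall}(w)$ along $I'$ and $I''$. The factors of $\mathcal N$ internal to $I'$ and $I''$ remain. The coefficients match because
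$$\frac1{l_a!}\binom{l_a}{|I'|}=\frac1{|I'|!\,|I''|!}.\qquad∎$$

## 4 Integration over compactified Jacobians

### 4.1 The integrals

Call a sheaf with $\chi=-1$ *stable* if no nonzero subsheaf has $\chi\ge0$. Call a sheaf with $\chi=0$ *semistable* if no subsheaf has $\chi>0$. These are Simpson's conditions, for any polarization, so the moduli spaces are projective over the base [Si].

Replace $H$ by a large power. Then, for every semistable $F$ on every subcurve, $F\otimes H$ is globally generated and has no $H^1$. The space $W(F)=H^0(F\otimes H)$ has dimension $\nu_a$ when $F$ has support $C_a$.

A tuple of linear forms on $W(F)$ is *stable* if the forms do not all vanish on $W(G)$ for any nonzero $G\subset F$ with $\chi(G)=0$. Semistable sheaves with a stable tuple of given length have a projective fine moduli space over $B_k$.

To see this, recall that Simpson's parameter scheme is affine over its projective quotient. The same holds after adding the linear forms. One-parameter subgroups with a limit in Simpson's scheme are filtrations by subsheaves with $\chi=0$. King's criterion [Ki] for the determinant character then selects exactly the stable tuples, and these have no automorphisms.

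Choose $\chi_a\in\{-1,0\}$ for each color.

- If $\chi_a=-1$, let $X_a$ be the moduli space of stable sheaves on $C_a$. It is empty where $C_a$ is disconnected. Otherwise it is a fine compactified Jacobian, whose fibers have pure dimension $g_a=1-\chi(\mathcal O_{C_a})$ [MRV, Theorem A].
- If $\chi_a=0$, let $X_a$ parametrize semistable sheaves with one stable form. Let $T_a$ be the relative tangent bundle of the bundle $\mathbb P(W)$ of quotient lines.

Let $\rho:X=\prod_{B_k}X_a\to B_k$ and $\gamma=\sum_a g_a$. Set
$$o_a=\frac1{\nu_a}\int\alpha\,\mathsf p^a_1,\qquad\vartheta=\sum_a\big(c_1(R\pi_*F_a)-\chi_ao_a\big).$$
Translation of color $a$ by $y$ adds $y$ to $o_a$. Hence $\vartheta$ does not depend on the choice of universal sheaves.

We adjoin $\vartheta$ to $\mathsf A$ as an invariant variable of weight 2. On the part of $\mathcal H_a$ joining $\chi_a=0$ to $\chi_a=-1$, we have
$$q^*\vartheta-q'^*\vartheta=h-o_a+\alpha/\nu_a .$$
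So (11) extends to $\mathsf A_a[\vartheta]$, with $\nabla\vartheta=h-o_a$. For invariant $\Phi\in\mathsf A[\vartheta]$, define
$$\mathbf I(\Phi)=(-1)^\gamma\rho_*\Big(\Phi\prod_{\chi_a=0}\frac{c_{\rm top}(T_a)}{\nu_a}\Big).$$

### 4.2 Wall-crossing

**Proposition 13.** *For homogeneous invariant $w\in\mathsf A_a[\vartheta]$,*
$$\mathbf I_{\chi_a=-1}(q'_*w)-\mathbf I_{\chi_a=0}(q_*w)=-j_*\,\mathbf I_{(\chi_1,\chi_2)=(-1,0)}\big(\operatorname{Wall}(w)+\text{invariant terms of lower weight}\big).$$

*Proof.* The other colors play no role, and we omit them. Let $\mathbb M$ parametrize

- a point of $\mathcal H_a$ with $F=F_a$ semistable,
- a quotient line $W(F)\to Q$,
- maps $\lambda_1:\mathcal L\otimes H_x\to\mathbb C$ and $\lambda_2:Q\to\mathbb C$ which induce a stable pair of forms on $W(F)$.

The space $\mathbb M$ is smooth by Lemma 5. It is projective over the moduli space of stable pairs of forms, hence over $B_k$.

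Let $\mathbb G_m$ act on the target of $\lambda_1$, with equivariant parameter $z$. The equivariant pushforward of $w\,c_{\rm top}(T_a)$ to $B_k$ is a polynomial in $z$. By localization [EG2], the coefficients of $z^{-1}$ in the fixed point contributions sum to zero.

By global generation, $\lambda_1$ alone is stable exactly when it is nonzero and $F'$ is stable. There are three fixed loci.

(i) The locus $\lambda_2=0$ is a $\mathbb P(W)$-bundle over the locus in $\mathcal H_a$ where $F'$ is stable. Its normal line has weight $-z$. It contributes $-(-1)^\gamma\nu_a\mathbf I(q'_*w)$.

(ii) The locus $\lambda_1=0$ is the pullback of $\mathcal H_a$ along $X_a\to\mathcal M$, with $\chi_a=0$. Its normal line has weight $z$. It contributes $(-1)^\gamma\nu_a\mathbf I(q_*w)$.

(iii) At any other fixed point, $F=F_1\oplus F_2$, with $F_1$ of weight $z$ and $F_2$ of weight 0. Each $\lambda_i$ is a stable form on $W(F_i)$. This locus lies over $B_{k+1}$. It is the product of the locus in $\mathcal H_1$ where $F_1'$ is stable with the space $X_2$ for $\chi_2=0$. Its normal bundle has class
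$$\operatorname{Ext}^1(F_1,F_2)+\operatorname{Ext}^1(F_2,F_1)+F_2^\vee|_x\otimes\mathcal L+W(F_1)^\vee\otimes Q .$$
The last summand cancels against the moving part of $c_{\rm top}(T_a)$, leaving $c_{\rm top}(T_2)$. The third has inverse Euler class $Y_2(h+z)$, which is 1 plus terms of negative weight.

Every extension of $F_1$ by $F_2$ on $S$ is annihilated by the equation of $C_a$. The Ext bundles can therefore be computed on $S$. They have rank $e=C_1\cdot C_2$, and
$$\mathrm{ch}\operatorname{Ext}^1(F_1,F_2)=-\int\mathrm{ch}(F_1^\vee)\,\mathrm{ch}(F_2)\,\mathrm{td}(T_S).$$
By (8), the product of their inverse Euler classes has leading term $(-1)^e\mathcal N$.

The class $\vartheta$ restricts to $q^*\vartheta$, which equals $q'^*\vartheta$ up to lower weight. By (11), we may also replace $q'_*$ by $q_*$ in the leading term. After splitting, $\gamma$ becomes $\gamma-e+1$. The contribution is therefore
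$$-(-1)^\gamma\nu_a\,j_*\mathbf I(\operatorname{Wall}(w)+\text{lower weight}).$$
The full integrand is invariant: translating color 1 amounts to shifting $z$, which preserves the coefficient of $z^{-1}$. Adding the three contributions proves the result. ∎

### 4.3 Integrals of minimal weight

Write $\vartheta^{[j]}=\vartheta^j/j!$ for $j\in\mathbb Z_{\ge0}$, and $\vartheta^{[j]}=0$ for all other $j\in\frac12\mathbb Z$.

**Theorem 14.** *Let $\Phi\in\mathsf A$ be invariant and homogeneous of weight $n$. For every choice of the $\chi_a$,*
$$\mathbf I(\vartheta^{[j]}\Phi)=\begin{cases}0&\text{if }2j+n<2\gamma,\\ \mathbf G(\Phi)&\text{if }2j+n=2\gamma.\end{cases}$$
*In particular, $\mathbf G(\Phi)=0$ if $n$ is odd or $n>2\gamma$.*

*Proof.* We use descending induction on $k$, then induction on $\mu=2j+n\le2\gamma$, and then induction on $n$.

Splitting a color lowers $2\gamma$ by $2e-2$, while Wall lowers weights by $2e-1$. By induction on $k$, the right side of Proposition 13 vanishes when $w$ has weight at most $2\gamma$. When $w$ has weight $2\gamma+1$, only the leading term survives, and it is computed by $\mathbf G$.

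*Step 1: independence of the $\chi_a$.* Apply Proposition 13 to $w=\vartheta^{[j]}\Phi\,\alpha/\nu_a$. Then $q_*w=\vartheta^{[j]}\Phi$. By (11), $q'_*w$ differs from this by terms of lower weight, whose integrals vanish by induction on $\mu$. The wall term vanishes too. Hence $\mathbf I(\vartheta^{[j]}\Phi)$ does not depend on $\chi_a$.

*Step 2: the case $n>0$.* Let $\Pi$ be translation of each color $a$ by $-o_a$. This is a ring projection onto the invariants, and it commutes with $q_*$.

By Lemma 6, $\Phi$ is a sum of terms $q_*(hw_0)$, with $w_0\in\mathsf A_a$ of weight $n-1$ for various $a$. For each term, put
$$w=\Pi w_0-\frac\alpha{\nu_a}\,q_*\Pi w_0 .$$
Then $w$ is invariant and $q_*w=0$. Moreover,
$$q_*(hw)=q_*\big((h-o_a)\Pi w_0\big)=\Pi q_*(hw_0).$$
Since $\Pi\Phi=\Phi$, we may assume $\Phi=q_*(hw)$.

Apply Proposition 13 to $\vartheta^{[j+1]}w$, which has weight $\mu+1$. By (11) and induction,
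$$\mathbf I(\vartheta^{[j]}\Phi)+\mathbf I(\vartheta^{[j+1]}\operatorname{Div}w)=\begin{cases}0&\text{if }\mu<2\gamma,\\-j_*\mathbf G(\operatorname{Wall}w)&\text{if }\mu=2\gamma.\end{cases}\tag{15}$$
Equation (15) also holds when $\vartheta^{[j+1]}=0$, since then $\mathbf G(\operatorname{Wall}w)=0$ in the second case, by induction on $k$. The element $\operatorname{Div}w$ has weight $n-2$. The claim now follows from induction on $n$ and Proposition 12.

*Step 3: the case $n=0$.* We may take $\Phi=1$ and all $\chi_a=-1$. For $j<\gamma$, the integral vanishes for dimension reasons.

For $j=\gamma$, it is a number, which we compute on a general fiber. There all $C_a$ are nonsingular, and $-\vartheta$ is numerically the sum of the theta divisors. The number is 1 if all $C_a$ are connected and 0 otherwise.

By Lemma 11(1), only splittings into disjoint subcurves contribute to $\mathbf G(1)$. Thus $\mathbf G(1)$ is the product over $a$ of the sums $\sum(-1)^{l-1}(l-1)!$, taken over partitions of $\pi_0(C_a)$, where $l$ is the number of blocks. Such a sum is 1 if $C_a$ is connected and 0 otherwise. ∎

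## 5 Proofs of Theorems 1 and 2

### 5.1 The double ramification cycle as an integral

Take $k=1$ and $\chi=-1$. The map $\rho:X\to B$ is projective. It is flat of relative dimension $g$, because $X$ is smooth and all fibers have dimension $g$. Set
$$\mathcal P=\det R\pi_*(F\otimes L)\otimes(\det R\pi_*F)^{-1},\qquad\ell=c_1(\mathcal P).$$
We use three known facts.

(a) Over nonsingular curves, $R\rho_*\mathcal P$ is a line bundle on the locus where $L$ is trivial, placed in degree $g$ [Mu, Section 13].

(b) If $C$ is an integral planar curve and $L$ is nontrivial of degree 0, then $\mathcal P$ has no cohomology on the compactified Jacobian [Ar].

(c) In a versal family of planar curves, the locus with total delta invariant $\delta$ has codimension at least $\delta$ [DH].

**Proposition 15.** *We have*
$$\mathsf{DR}=(-1)^g\rho_*\big[e^\ell\,\mathrm{td}(T_{X/B})\big]_{2g}.\tag{16}$$

*Proof.* We adapt the support estimate of [Ar] to arbitrary multidegree. Suppose $H^i(X_b,\mathcal P)\ne0$. Write $L=\mathcal O(\sum n_rx_r)$ on $C=C_b$, with the $x_r$ nonsingular. Up to a constant line, the fiber of $\mathcal P$ at $F$ is $\bigotimes F_{x_r}^{n_r}$.

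The same expression defines a line bundle $\mathcal P^0$ on the group $J^0$ of line bundles of multidegree zero. The action $J^0\times X_b\to X_b$ pulls $\mathcal P$ back to $\mathcal P^0\boxtimes\mathcal P$. Hence
$$H^i(X_b,\mathcal P)\otimes\mathcal O_{J^0}\cong H^i(X_b,\mathcal P)\otimes\mathcal P^0 .$$
Taking determinants shows that $\mathcal P^0$ is torsion. Pulling back along $x\mapsto\mathcal O(x-x_0)$ on each component shows that $L$ is torsion on the nonsingular locus of $C$.

The pullback of $L$ to the normalization $\tilde C$ therefore lies in a fixed countable subset of $\operatorname{Pic}(\tilde C)$. This imposes $\tilde g=h^1(\mathcal O_{\tilde C})$ conditions on $L$. If $C$ has $v$ irreducible components, then
$$\delta+\tilde g=g+v-1 .\tag{17}$$
By (c) and (17), the part of the support of $R\rho_*\mathcal P$ over reducible curves has codimension greater than $g$. By (b), the same holds over singular integral curves. By (a),
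$$\mathrm{ch}_g(R\rho_*\mathcal P)=(-1)^g\mathsf{DR}.$$
Grothendieck–Riemann–Roch now gives (16). ∎

### 5.2 Evaluation

The class $\ell$ is invariant, with leading term $\int\xi\mathsf p_1$. By Lemma 9, $[e^\ell\mathrm{td}(T_{X/B})]_n$ is represented by an invariant element of weight at most $n$. Its weight $n$ term is the weight $n$ part $\Psi_n$ of
$$\Psi=\exp\int(\xi\mathsf p_1+U_1).$$
For a splitting into $k$ colors, the definitions give
$$\Psi(y)\,\mathcal N=\frac{e^{\sum d_ay_a}}{\prod_{a<b}s(y_{ab})^{2C_a\cdot C_b}}\,\exp\int\Big(U_k+\xi\sum_a\mathsf p_1^a\Big).$$
The series $U_k$ is unchanged by simultaneous translation of all colors. Completing the square in (3) therefore gives
$$\Big\langle\exp\int\Big(U_k+\xi\sum_a\mathsf p^a_1\Big)\Big\rangle=\exp\int\Big(\mathcal F_k-\frac{\xi^2}2\sum_am_a\Big)=e^{-\eta/2}\exp\int\mathcal F_k .$$
By Lemma 11(1) and symmetry in the colors, $\mathbf G(\Psi)$ is exactly (5).

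To compare degrees, put $e=\sum_{a<b}C_a\cdot C_b$. The part of $\Psi_n(y)\mathcal N$ of degree zero in $y$ has weight and codimension both equal to $n-2e$. Each step of the recursion (12) lowers the weight by 2 and the codimension by 1. Averaging thus gives codimension $n/2-e$, and $j_{k*}$ adds $e$. Hence
$$\mathbf G(\Psi_{2c})=\mathsf P^c_{g,\emptyset}.\tag{18}$$
Theorem 14 now gives, for every $c\ge0$,
$$\mathsf P^c_{g,\emptyset}=(-1)^g\rho_*\Big(\vartheta^{[g-c]}\,\big[e^\ell\,\mathrm{td}(T_{X/B})\big]_{2c}\Big).\tag{19}$$
For $c=g$, this and Proposition 15 prove Theorem 1. For $c>g$, the right side is zero, which proves Theorem 2. ∎

## 6 Comparison to Pixton's formula

### 6.1 Sums over roots of unity

**Lemma 16.** *Let $f$ be a polynomial in the $e^{y_{ab}}$ and $(e^{y_{ab}}-1)^{-1}$, for distinct $a,b\in I$. Sum $f/r$ over all tuples of distinct $r$-th roots of unity $e^{y_a}$. For large $r$, the result is a polynomial in $r$ with constant term $\Lambda_I(f)$.*

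*Proof.* The case $|I|=1$ is clear. Otherwise, apply the residue theorem in the variable $e^{y_i}$ to
$$f\,\frac{r\,dy_i}{e^{ry_i}-1}.$$
For large $r$, there is no pole at infinity. The residue at zero is $r$ times a fixed function of the same type in the other variables.

The residues at $y_i=y_b$ are polynomials in $r$ with coefficients of that type. Their constant terms are $\operatorname{Res}_{y_i=y_b}f/y_{ib}$. The remaining residues give the sum over $e^{y_i}$. The result follows by induction from Lemma 11(2). ∎

### 6.2 Proof of Theorem 3

We describe boundary classes by compatible power series in variables $\ell_e$, indexed by the edges of dual graphs, as in [HMPPS]. A factor $\ell_e^{n}$ with $n>0$ means that the node $e$ is imposed and decorated by $(-\psi_h-\psi_{h'})^{n-1}$.

In these terms, Pixton's class is $e^{-\eta/2}$ times the constant term in $r$ of
$$r^{-h^1(\Gamma)}\sum_{w}\prod_e\exp\big(w_e(r-w_e)\ell_e/2\big),\tag{20}$$
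where $w$ runs over the weightings mod $r$ for the given multidegree.

For an edge $e$, let $\mathbb E$ be the formal Gaussian average over a variable $z$ of variance $-\ell_e$. If $e^{ry}=1$ and $z'=z+r\ell_e/2$, then
$$\frac1r\sum_{w=0}^{r-1}e^{wy+w(r-w)\ell_e/2}=\mathbb E\Big[\frac{e^{rz'}-1}{r(e^{y+z'}-1)}\Big].$$
The coefficients on the right are polynomial in $r$. At $r=0$, the right side becomes
$$\phi_e(y)=\mathbb E\Big[\frac z{e^{y+z}-1}\Big]=\ell_e\,\mathbb E\big[s(y+z)^{-2}\big].\tag{21}$$
The second equality is integration by parts. For $y=0$, we substitute before expanding and use the rule $\mathbb E[z^{-2}]=1/\ell_e$, which integration by parts requires.

Impose the vertex conditions on $w$ by summing over an $r$-th root of unity $e^{y_v}$ at each vertex. Group together the vertices with equal roots. By Lemma 16, the constant term of (20) is
$$\sum_{\text{partitions of the vertices}}\Lambda\Big(e^{\sum d_ay_a}\prod_e\phi_e(y_{a(e)}-y_{b(e)})\Big),\tag{22}$$
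where $a(e)$ and $b(e)$ are the blocks containing the ends of $e$.

Now consider (5). The pushforward $j_{k*}$ sums over ordered partitions of the vertices and multiplies by $\ell_e$ for each edge joining different blocks. At a node, $\ell_e=t_1+t_2$. By (4), $\int\mathcal F_k$ is the sum over the nodes of the specializations of $\mathcal F_k/t_1t_2$. Colors absent from a node have $m=0$ and do not contribute.

Let $x,x'$ be independent Gaussian variables of variances $-t_1,-t_2$, and put $z=x-x'$.

- At a node joining colors $a\ne b$, we have $m_a=t_2$ and $m_b=t_1$. The averages (2) are realized by $\mathsf p^a_j=t_2x^j$ and $\mathsf p^b_j=t_1x'^j$. Including the factor $\ell_e/s(y_{ab})^2$, the node contributes $\ell_e\mathbb E[s(y_{ab}+z)^{-2}]=\phi_e(y_{ab})$.
- At a node of $C_a$, we have $m_a=t_1+t_2$. Take $\mathsf p^a_j=t_2x^j+t_1x'^j$. Integration by parts shows that $O\mapsto\mathbb E[z^{-2}O]/\mathbb E[z^{-2}]$ satisfies (2). Here $e^{U_k/t_1t_2}=z^2/s(z)^2$, so the node contributes $\phi_e(0)$ by (21).

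By Lemma 11(1), the sum over $k$ in (5) is therefore (22). ∎

## 7 Consequences and connections

### 7.1 Polynomiality

Since $\Psi_{2c}$ has degree at most $2c$ in $\xi$, equation (18) gives the following extension of the polynomiality theorem of Pixton and Spelier [Pi, Sp].

**Corollary 17.** *Let $L_1,\dots,L_s$ be line bundles of degree 0 on a projective family of connected planar curves of genus $g$. The double ramification cycle of $\bigotimes L_i^{b_i}$ is a polynomial of degree at most $2g$ in $b_1,\dots,b_s$.*

### 7.2 Connections to earlier results

The closest antecedent of Theorem 14 is [BMP, Theorem 1.1]. There, monomials in divisors of weight at most $2g$ are pushed forward from compactified Jacobians of stable curves, using the nodal double ramification formula. That paper also reproves the formula on Jacobians of treelike curves by Fourier methods. Our weight is the Chern filtration, studied for integral planar curves in [MSY].

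Several tools are borrowed.

- Proposition 15 adapts Arinkin's argument [Ar].
- The calculus of Hecke correspondences follows [Ne]; see also [HMMS].
- The use of first higher Chow groups in Lemma 7 follows [BS].
- The master space, the insertion of $c_{\rm top}(T_a)$ and the residue bracket come from [Mo, Jo].
- Lemma 16 is a case of Szenes's residue method [Sz]. Formula (22) is related to Zagier's spanning tree formula, recorded in [Pi].
- The Chern–Simons matrix model with several groups of eigenvalues appears in [AKMV], and the $\beta$-deformation with one group in [BMS].

Two restrictions remain. For non-nodal curves, we treat only projective families, and we do not know whether the formula holds on the unpolarized stack. We also make no claim for non-planar singularities: planarity is used both in Lemma 5 and in the estimate (c).
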